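# Every Polish group is a quotient of a closed subgroup of the unitary group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed subgroup of $U(\ell^2)$ that has every Polish group as a topological quotient. This answers a question of Kechris and implies that $U(\ell^2)$ induces a complete orbit equivalence relation. By a second argument we show that the free topological group of every Tychonoff space embeds in a unitary group. This answers two questions in Pestov's list and proves a conjecture of Uspenskij.

## 1. Introduction

Unitary groups carry the strong operator topology. A topological group is *unitarily representable* if it is isomorphic to a topological subgroup of $U(\mathcal H)$ for some Hilbert space $\mathcal H$. Many Polish groups are not, and some have no nontrivial continuous unitary representation at all. Questions 34–36 of Pestov's list [P] are the following.

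1. (Kechris) Is every Polish group a topological quotient of a subgroup of $U(\ell^2)$?
2. Is the free topological group $F(X)$ unitarily representable for every compact metrizable $X$?
3. Is it unitarily representable for every Tychonoff $X$?

### Previous results

Gao and Pestov [GP] answered Question 1 positively for abelian Polish groups. Galindo [Gal] proved that free *abelian* topological groups of compact spaces are unitarily representable, and Uspenskij [U] extended this to all Tychonoff spaces. Uspenskij also conjectured that every $F(X)$ embeds in the isometry group of a metric subspace of some $L^1(\mu)$ [U, Conjecture 4.1]. He showed that this would answer all three questions.

Ding [D] constructed Polish groups that have every Polish group as a quotient, using the metrics of Ding and Gao [DG]. That construction does not supply an embedding in a unitary group.

An orbit equivalence relation is *complete* if the orbit equivalence relation of every Borel action of a Polish group is Borel reducible to it. Ding, Li and Peng [DLP] recently showed that a non-universal Polish group can induce a complete relation. Hevessy and Vejnar [HV] gave an example that has an injective continuous unitary representation. Injectivity alone does not allow the action to be transferred to $U(\ell^2)$.

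To my knowledge, all three questions have remained open.

### New results

Let $S_\infty$ act on the real space $\ell^p$ by permuting coordinates.

**Theorem A.** *There is a Polish group $W$ such that:*

1. *every Polish group is a topological quotient of $W$;*
2. *$W$ is isomorphic to a closed subgroup of $U(\ell^2)$, and to a closed subgroup of $\ell^p\rtimes S_\infty$ for every $1\le p<\infty$.*

**Corollary B.** *Each of the groups $U(\ell^2)$ and $\ell^p\rtimes S_\infty$, $1\le p<\infty$, induces a complete orbit equivalence relation.*

**Theorem C.** *The free topological group of every Tychonoff space is unitarily representable. Hence every Hausdorff topological group is a topological quotient of a unitarily representable group.*

Hilbert spaces embed isometrically in $L^1$ spaces by means of Gaussian variables, so Theorem C proves Uspenskij's conjecture. The proofs of Theorems A and C are independent.

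### Method and credit

The starting point is the idea of Paolini and Shelah [PS]. They metrize a graph product by truncating its generators at successive levels and recording the first level at which a word survives. They then pass to the completion. The balls at the identity in their metric are subgroups, so all quotients are non-Archimedean.

For Theorem A we keep the tower of levels and make two changes. We replace the kernels of the truncations by smaller, non-normal subgroups whose coset spaces are trees. We then use distance in these trees to record *how much* of a word survives at each level. Non-crossing matchings are used as in [DG]. Controlling only finitely many conjugators at each scale is also a feature of [D].

For Theorem C the truncation is made random and position-dependent, and is combined with Reidemeister–Schreier rewriting and the Fox derivative. The main new estimate is Lemma 3. Random hyperplanes, correlated rounding, and the use of random partitions to bound matching costs are familiar tools; see [C].

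### Standard facts

A *seminorm* on a group is a nonnegative function $N$ with $N(1)=0$, $N(g^{-1})=N(g)$ and $N(gh)\le N(g)+N(h)$. We use the following facts; see [AT], [BHV], [G] and [S].

**(F1)** A continuous homomorphism from a dense subgroup of a Polish group into a Polish group extends continuously. In particular, Polish groups with topologically isomorphic dense subgroups are isomorphic.

**(F2)** A nonmeagre analytic subgroup of a Polish group is open. A continuous surjective homomorphism between Polish groups is open.

**(F3)** If $Q$ is a positive semidefinite quadratic form on a real vector space, then $e^{-Q(u-v)}$ is a positive definite kernel (Schoenberg). A positive definite function $\varphi$ with $\varphi(1)=1$ has the form $\langle\pi(\cdot)\xi,\xi\rangle$ for a unitary representation $\pi$ with cyclic unit vector $\xi$. This GNS representation is continuous if $\varphi$ is.

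**(F4)** Let $\alpha_y$ be automorphisms of subgroups $K_y\le H$, and let
$$P=\langle H,(t_y)\mid t_yht_y^{-1}=\alpha_y(h)\text{ for }h\in K_y\rangle.$$
Then $H$ embeds in $P$. The graph with vertex set $P/H$ and oriented edges $(gK_y,y)$ from $gH$ to $gt_yH$ is a tree.

**(F5)** Every identity neighbourhood in a topological group contains $\{N<1\}$ for some continuous seminorm $N$.

**(F6)** Given a continuous pseudometric $d$ on a space $X$ and $\eta>0$, there is a locally finite continuous partition of unity $(g_z)_{z\in X}$ such that $g_z(x)>0$ implies $d(x,z)<\eta$.

## 2. Proof of Theorem A

### 2.1. A tower of trees

Let $F$ be the free group on letters $x_{n,i}$, $n,i\ge1$, with word length $|\cdot|$. The letter $x_{n,i}$ and its inverse have *level* $n$. Put
$$X_n=\{x_{n,i}:i\ge1\},\qquad A_n=\langle x_{k,i}:k,i<n\rangle .$$
The groups $A_n$ are finitely generated and increase to $F$. For a letter or inverse letter $s$, let $\nu(s)$ be the least $n$ with $s\in A_n$. Define
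$$H_m=\langle\, axa^{-1}: n\ge m,\ x\in X_n,\ a\in A_n\,\rangle .$$

Then $F=H_1\ge H_2\ge\cdots$, and $A_m$ normalizes $H_m$. The truncation that deletes all letters of level at least $m$ kills $H_m$, so $\bigcap_mH_m=\{1\}$.

Fix $m$. Each letter $y$ of level less than $m$ normalizes the subgroup
$$K_y=H_{\max(m,\nu(y))}\le H_m.$$
Let $T_m$ be the graph with vertex set $F/H_m$ and, for each such $y$, oriented edges $(gK_y,y)$ from $gH_m$ to $gyH_m$.

**Lemma 1.** *$T_m$ is a tree.*

*Proof.* Form $P$ as in (F4), with $H=H_m$ and $\alpha_y(h)=yhy^{-1}$. Write $[h]$ for the copy of $h\in H_m$ in $P$. Define $\alpha:P\to F$ by $[h]\mapsto h$ and $t_y\mapsto y$. Define $\beta:F\to P$ on letters by $\beta(y)=t_y$ if $y$ has level less than $m$, and $\beta(y)=[y]$ otherwise. Clearly $\alpha\beta=\mathrm{id}$.

We claim that $\beta(axa^{-1})=[axa^{-1}]$ for $n\ge m$, $x\in X_n$ and $a\in A_n$. Induct on $|a|$; the case $a=1$ is the definition. Write $a=y^{\pm1}a'$ in reduced form and put $h=a'xa'^{-1}\in H_n$. By induction $\beta(h)=[h]$.

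If $y$ has level at least $m$, the claim follows by multiplying in $H_m$. Otherwise $h\in K_y$, because $n\ge\max(m,\nu(y))$, and the claim follows from the defining relation for $t_y$.

Thus $\beta\alpha=\mathrm{id}$. So $\alpha$ is an isomorphism and (F4) applies. ∎

Let $o_m$ be the vertex $H_m$, and let $L_m(w)$ be the distance from $o_m$ to $wo_m$. A word traces a path from $o_m$: letters of level less than $m$ cross one edge, and the other letters do not move. Hence $L_m(w)\le|w|$.

The description of the edges gives a criterion for backtracking.

> **(B)** Let $s,s'$ be letters or inverse letters of level less than $m$, and let $u\in H_m$. In the path of $sus'$, the step $s'$ reverses the step $s$ if and only if $s'=s^{-1}$ and $u\in H_{\max(m,\nu(s))}$.

### 2.2. Decomposing a word

**Lemma 2.** *Every $w\in F$ is a product of factors $ax^{\pm1}a^{-1}$ such that, for every $n$:*

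- *at most $L_{n+1}(w)$ factors have $x\in X_n$;*
- *in each of these factors, $a\in A_n$ and $|a|\le L_{n+1}(w)$.*

*Proof.* Let $w=s_1\cdots s_l$ be reduced. The *gaps* of a set $S\subseteq\{1,\dots,l\}$ are the subwords before, between and after the positions of $S$. Call $S$ an *$m$-skeleton* if its gaps lie in $H_m$, its letters have level less than $m$, and the edges they cross form a path without backtracking in $T_m$.

Such a path is a geodesic. Therefore an $m$-skeleton has exactly $L_m(w)$ elements, and it has the following property.

> **(∗)** If $i<p<j$ belong to an $m$-skeleton, then $s_{i+1}\cdots s_{j-1}\notin H_m$.

If $M$ exceeds all levels occurring in $w$, then $S_M=\{1,\dots,l\}$ is an $M$-skeleton by (B). Given an $(m+1)$-skeleton $S_{m+1}$, we obtain an $m$-skeleton $S_m\subseteq S_{m+1}$ in two steps.

First discard the positions whose letters have level $m$, and call them *singles of level $m$*. All gaps now lie in $H_m$.

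Then, as long as the path in $T_m$ backtracks, discard two consecutive remaining positions $i<j$ that form a backtrack, and call $(i,j)$ a *pair*. By (B),
$$s_j=s_i^{-1},\qquad s_{i+1}\cdots s_{j-1}\in H_{\max(m,\nu(s_i))}.\tag{1}$$
Since $s_i$ normalizes this subgroup, the gaps remain in $H_m$.

The process ends with $S_1=\varnothing$, so every position is a single or belongs to a pair. When a pair is discarded, all positions inside it have already been discarded. In particular, pairs do not cross.

For a single $p$, let $a_p$ be the product, from left to right, of the letters $s_i$ over all pairs $(i,j)$ with $i<p<j$. Repeated use of $s(uv)s^{-1}=(sus^{-1})(svs^{-1})$ gives
$$w=\prod_{p\text{ single}}a_ps_pa_p^{-1}.$$

The singles of level $n$ lie in $S_{n+1}$, so there are at most $L_{n+1}(w)$ of them. Let $p$ be one, and let $(i,j)$ be a pair enclosing it. The pair was discarded after $p$, so $i,p,j\in S_{n+1}$. This gives $|a_p|\le L_{n+1}(w)$.

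If $\nu(s_i)\ge n+1$, then (1) contradicts (∗) for $S_{n+1}$. Hence $s_i\in A_n$ for every such pair, and $a_p\in A_n$. ∎

### 2.3. The group $W$

Put
$$\psi(w)=\sum_{m\ge1}2^{-m}L_m(w).$$
This is a seminorm that vanishes only at $1$. For $x\in X_n$ we have $\psi(x)=2^{-n}$.

Let $E$ be the disjoint union of the edge sets of the trees $T_m$. It is countably infinite, and the action of $F$ gives a homomorphism $\sigma:F\to\mathrm{Sym}(E)$. Let $c_m(w)$ be the signed indicator function of the geodesic from $o_m$ to $wo_m$. Since $T_m$ is a tree, $c_m(vw)=c_m(v)+v\,c_m(w)$. For $1\le p<\infty$ put
$$b_p(w)=\sum_m2^{-m/p}c_m(w),\qquad\text{so that}\qquad \|b_p(w)\|_p^p=\psi(w).$$
Then $j_p=(b_p,\sigma)$ is an injective homomorphism from $F$ into the Polish group $\ell^p(E)\rtimes\mathrm{Sym}(E)$.

We claim that $j_p(w_i)\to1$ if and only if $\psi(w_i)\to0$. It suffices to show that $\psi(w_i)\to0$ implies $\sigma(w_i)\to1$. Every edge stabilizer has the form $gH_kg^{-1}$. It contains $H_n$ whenever $n\ge k$ and $g\in A_n$. Since $\psi(w)<2^{-n}$ implies $w\in H_n$, the claim follows.

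Thus all the maps $j_p$ induce the same group topology on $F$, namely that of $\psi$. Let $W$ be the closure of $j_1(F)$, and regard $F$ as a dense subgroup of $W$. By (F1), $W$ is isomorphic to the closure of $j_p(F)$ for every $p$.

We have $\psi(v^{-1}w)=\|b_2(w)-b_2(v)\|_2^2$. By (F3), $e^{-\psi}$ is a continuous positive definite function on $F$. Its GNS representation $\pi$ is continuous and injective. It acts on a separable space, which we may take to be $\ell^2$ after passing to a multiple.

If $\pi(w_i)\to1$, then $e^{-\psi(w_i)}\to1$. So $\pi$ is a topological embedding, and by (F1) the closure of $\pi(F)$ is isomorphic to $W$. This proves part 2 of Theorem A.

### 2.4. Mapping $W$ onto a Polish group

Let $G$ be Polish. Fix a compatible left-invariant metric $d$ and put $\|g\|=d(1,g)$. We define a homomorphism $q:F\to G$ one level at a time.

Let $q$ map $X_1$ onto a dense subset of $V_1=G$. Suppose $n\ge2$ and $q$ is defined on all lower levels, hence on $A_n$. Put
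$$V_n=\{g\in G:\ \|q(a)gq(a)^{-1}\|<4^{-n}\text{ for all }a\in A_n\text{ with }|a|\le2^n\}.$$
Only finitely many $a$ occur, so $V_n$ is an open identity neighbourhood. Let $q$ map $X_n$ onto a dense subset of $V_n$.

Suppose $\psi(w)<1/4$. Then $L_2(w)=0$, and $L_{n+1}(w)\le2^n$ for all $n$. Lemma 2 gives
$$\|q(w)\|\le\sum_{n\ge2}4^{-n}L_{n+1}(w)\le\psi(w).$$
So $q$ is continuous, and it extends to a continuous homomorphism $\bar q:W\to G$.

Every identity neighbourhood of $W$ contains some $X_n$, whose image is dense in $V_n$. Hence the image of every nonempty open subset of $W$ is somewhere dense. It follows that preimages of closed nowhere dense sets are nowhere dense. By the Baire category theorem in $W$, the analytic subgroup $\bar q(W)$ is nonmeagre.

By (F2) this subgroup is open. It is also dense, so it equals $G$. By (F2) again, $\bar q$ is open. This proves Theorem A. ∎

*Proof of Corollary B.* Let $\Gamma$ be one of the listed groups. By Theorem A(1), every orbit equivalence relation is induced by a Borel action of $W$. Since $W$ is a closed subgroup of $\Gamma$, the Mackey–Hjorth extension theorem [G, Theorem 3.5.2] Borel reduces this relation to one induced by $\Gamma$. By a theorem of Becker and Kechris [G, Theorem 3.3.4], all relations induced by $\Gamma$ are Borel reducible to a single one of them. ∎

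## 3. Proof of Theorem C

We need continuous positive definite functions on $F(X)$ that are small outside a given identity neighbourhood. Without continuity this is trivial: take the indicator function of $\{1\}$. We construct an operation that preserves smallness and reduces discontinuity, and then iterate it.

### 3.1. An inequality for integer-valued functions

Put $p_n=n^{-1/2}-(n+1)^{-1/2}$ for $n\ge1$. Then
$$\sum_{j\ge n}p_j=n^{-1/2},\qquad p_n\ge\tfrac16n^{-3/2}.$$
Define
$$\omega(t)=1-\sum_{n\ge1}p_n\Big(1-\frac{\arccos(1-t)}{\pi}\Big)^n .$$
The function $\omega:[0,1]\to[0,1]$ is continuous and increasing, and $\omega(0)=0$.

**Lemma 3.** *Let $\kappa:Y\times Y\to[0,1]$ be a positive definite kernel equal to $1$ on the diagonal. For finitely supported $\mu:Y\to\mathbb R$ put*
$$Q(\mu)=\sum_{a,b}\mu(a)\mu(b)\big(1-\omega(1-\kappa(a,b))\big).$$
*Then $Q$ is positive semidefinite. If $\mu$ is integer-valued and $f:Y\to[-1,1]$ satisfies $|f(a)-f(b)|\le1-\kappa(a,b)$ for all $a,b$, then*
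$$\Big|\sum_a\mu(a)f(a)\Big|\le124\,Q(\mu)^2 .$$

*Proof.* We may assume that $Y$ is finite. Realize $\kappa$ as the Gram matrix of unit vectors in a Euclidean space. A uniformly random hyperplane through the origin separates $a$ and $b$ with probability $\theta(a,b)=\arccos(\kappa(a,b))/\pi$. Note that $1-\kappa\le5\theta^2$.

Take an independent sequence of such hyperplanes, and let $\Pi_n$ be the partition of $Y$ cut out by the first $n$. Two points lie in the same cell with probability $(1-\theta)^n$. Hence
$$Q(\mu)=\sum_np_n\,\mathbb E\sum_{C\in\Pi_n}\mu(C)^2\ge0 .$$

Now let $\mu$ be integer-valued, and write $Q=Q(\mu)$. Put
$$s_n=\sum_{C\in\Pi_n}|\mu(C)|,\qquad Z=\sum_np_ns_n.$$
Since $|k|\le k^2$ for integers $k$, we have $\mathbb EZ\le Q$. So the event $\mathcal E=\{Z\le2Q\}$ has probability at least $1/2$. The sequence $s_n$ is nondecreasing, so $Z\ge n^{-1/2}s_n$. Thus
$$s_n\le2Q\sqrt n\quad\text{for all }n,\text{ on }\mathcal E.\tag{2}$$

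*A matching.* Place $|\mu(a)|$ particles at each point $a$, with the sign of $\mu(a)$. Let $R$ be the total number of particles. Fix $m$, and let $S_{m+1}$ be the set of all particles.

For $n=m,\dots,1$, obtain $S_n$ from $S_{n+1}$ by removing a maximal family of disjoint pairs, each consisting of two particles of opposite sign in the same cell of $\Pi_n$. Use a fixed deterministic rule to choose the family. The particles of $S_n$ in a cell $C$ of $\Pi_n$ all have the same sign, and their signed count is $\mu(C)$. So $|S_n|=s_n$ for $n\le m$.

*Its cost.* For two particles $i,j$, let $\theta_n=\theta_n(i,j)$ be the proportion of the first $n$ hyperplanes that separate them. Let $\mathcal G_n$ be the $\sigma$-field of events invariant under permutations of the first $n$ hyperplanes. These $\sigma$-fields decrease, and $\theta_n$, $s_n$ and $S_n$ are $\mathcal G_n$-measurable. Moreover,
$$\mathbb E(\theta_{n-1}\mid\mathcal G_n)=\theta_n,\qquad|\theta_{n-1}-\theta_n|\le1/n .$$
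Consequently the terms of
$$\xi_{ij}=(\theta_m-\theta)+\sum_{n=2}^m\mathbf 1\big[i,j\in S_n,\ s_n\le2Q\sqrt n\,\big]\,(\theta_{n-1}-\theta_n)$$
are orthogonal in $L^2$. The first term has second moment at most $1/m$. The set $S_n$ contains at most $s_n^2$ pairs. Summing over all unordered pairs of particles gives
$$\mathbb E\sum_{\{i,j\}}\xi_{ij}^2\le\frac{R^2}m+2Q\sum_nn^{-3/2}\,\mathbb Es_n\le\frac{R^2}m+12Q^2.\tag{3}$$

Suppose that $\mathcal E$ occurs and that $i,j$ are removed as a pair at step $n$. By (2) the sum telescopes, giving $\xi_{ij}=\theta_n-\theta=-\theta$. The number of particles never removed is $s_1\le s_1^2\le4Q^2$. Therefore, on $\mathcal E$,
$$\Big|\sum_a\mu(a)f(a)\Big|\le4Q^2+5\sum_{\{i,j\}}\xi_{ij}^2 .$$
Averaging over $\mathcal E$ and using (3), we bound the left side by $124Q^2+10R^2/m$. Let $m\to\infty$. ∎

### 3.2. Measuring discontinuity

Fix a topological group $G$. A *datum* is a triple $(X,q,N)$, where $X$ is a nonempty topological space, $q:X\to G$ is continuous, and $N$ is a continuous seminorm on $G$. Until §3.5 we treat $F(X)$ as an abstract free group. We extend $q$ to a homomorphism on it.

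Let $\mathcal C(X,q,N)$ be the set of positive definite functions $\varphi:F(X)\to[0,1]$ such that $\varphi(1)=1$ and
$$N(q(w))\ge1\ \Longrightarrow\ \varphi(w)\le\tfrac12 .$$
This set is compact under pointwise convergence. It contains the indicator function of $\{1\}$.

For $\mathbf x\in X^l$ and $\varepsilon\in\{\pm1\}^l$, write $\mathbf x^\varepsilon=x_1^{\varepsilon_1}\cdots x_l^{\varepsilon_l}$. The *defect* of a nonempty family $\mathcal A\subseteq\mathcal C(X,q,N)$ at length $r$ is
$$D_r(\mathcal A)=\sup_{l\le r,\ \varepsilon,\ \mathbf x}\ \limsup_{\mathbf y\to\mathbf x}\ \sup_{\varphi\in\mathcal A}\Big(1-\varphi\big((\mathbf x^\varepsilon)^{-1}\mathbf y^\varepsilon\big)\Big).$$
Here $\limsup$ means the infimum, over neighbourhoods of $\mathbf x$, of the supremum on the neighbourhood. The defect lies in $[0,1]$, is nondecreasing in $r$, and is unchanged when $\mathcal A$ is replaced by its pointwise closure.

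### 3.3. Making the generators small

**Lemma 4.** *Let $(X,q,N)$ be a datum and let $\delta>0$. There are a datum $(X',q',N)$ with $N\circ q'\le\delta$ on $X'$, and a map*
$$\Lambda:\mathcal C(X',q',N)\to\mathcal C(X,q,N),$$
*such that $D_r(\Lambda(\mathcal A))\le D_r(\mathcal A)$ for all $r$ and all nonempty $\mathcal A$.*

*Proof.* Let $T$ be the discrete set of finite strings $t=(z_1,e_1)\cdots(z_n,e_n)$ with $z_i\in X$ and $e_i=\pm1$. Put $h_t=q(z_1)^{e_1}\cdots q(z_n)^{e_n}$. For nonempty $t$, let $t^-$ be $t$ without its last entry.

*Random truncation.* For $t\in T$ and $e=\pm1$, apply (F6) with $\eta=\delta$ to the continuous pseudometric
$$d_{t,e}(x,z)=N\big(h_t\,q(x)^eq(z)^{-e}\,h_t^{-1}\big).$$
Call the resulting partition of unity $(g^{t,e}_z)_{z\in X}$. Let $(U_z)_{z\in X}$ be independent and uniform on $[1,2]$. Let $\rho_{t,e}(x)$ be the $z$ that maximizes $U_z\,g_z^{t,e}(x)$, with ties broken by a fixed well-ordering.

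For fixed $x$, this random point has finitely many possible values and depends on finitely many $U_z$. It always satisfies $d_{t,e}(x,\rho_{t,e}(x))<\delta$. Near $x$ only finitely many of the functions $g_z^{t,e}$ are nonzero, and the maximizer at $x$ is almost surely unique. Hence
$$\mathbb P\big(\rho_{t,e}(y)\ne\rho_{t,e}(x)\big)\to0\quad\text{as }y\to x.\tag{4}$$

*A random action.* By induction on the length of $t$, define
$$t\cdot x^e=\begin{cases}t^-&\text{if }t\ne\varnothing\text{ and }t^-\cdot x^{-e}=t,\\ t\,(\rho_{t,e}(x),e)&\text{otherwise,}\end{cases}$$
where the second line appends an entry to $t$. In both cases $(t\cdot x^e)\cdot x^{-e}=t$. We thus obtain a random right action of $F(X)$ on $T$. Every step is either of the second kind or the reverse of one, so
$$N\big(h_t\,q(x)\,h_{t\cdot x}^{-1}\big)<\delta.$$

Define a subspace of $T\times X\times T$ and a continuous map on it by
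$$X'=\{(t,x,u):N(h_tq(x)h_u^{-1})<\delta\},\qquad q'(t,x,u)=h_tq(x)h_u^{-1}.$$
Let $\beta:T\times F(X)\to F(X')$ be the random cocycle determined by
$$\beta(t,x)=(t,x,t\cdot x),\qquad\beta(t,vw)=\beta(t,v)\,\beta(t\cdot v,w).$$
Then $q'(\beta(t,w))=h_tq(w)h_{t\cdot w}^{-1}$. Let $K$ be the stabilizer of the empty string. On $K$, the map $\beta(\varnothing,\cdot)$ is a homomorphism and $q'(\beta(\varnothing,w))=q(w)$. Put
$$(\Lambda\varphi)(w)=\mathbb E\big[\mathbf 1_K(w)\,\varphi(\beta(\varnothing,w))\big].$$
For fixed $w$ the integrand is a measurable function of finitely many $U_z$. A positive definite function on a subgroup remains positive definite when extended by zero. It follows that $\Lambda\varphi\in\mathcal C(X,q,N)$.

*The defect.* Fix $l\le r$, $\varepsilon$ and $\mathbf x$. Define the random trajectory $\tau(\mathbf x)=(t_0,\dots,t_l)$ by $t_l=\varnothing$ and $t_{j-1}=t_j\cdot x_j^{-\varepsilon_j}$. It has finitely many possible values, and it is determined by finitely many of the points $\rho_{t,e}(x_j)$. By (4),
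$$\mathbb P\big(\tau(\mathbf y)\ne\tau(\mathbf x)\big)\to0\quad\text{as }\mathbf y\to\mathbf x.$$

Suppose $\tau(\mathbf y)=\tau(\mathbf x)=(t_0,\dots,t_l)$. Put $x_j'=(t_{j-1},x_j,t_j)$ if $\varepsilon_j=1$, and $x_j'=(t_j,x_j,t_{j-1})$ otherwise. Define $y_j'$ in the same way. All these points lie in $X'$. The element $(\mathbf x^\varepsilon)^{-1}\mathbf y^\varepsilon$ lies in $K$, and $\beta(\varnothing,\cdot)$ sends it to $((\mathbf x')^\varepsilon)^{-1}(\mathbf y')^\varepsilon$.

For each of the finitely many trajectories, $\mathbf y'$ lies in any prescribed neighbourhood of $\mathbf x'$ once $\mathbf y$ is close enough to $\mathbf x$. Taking expectations gives $D_r(\Lambda(\mathcal A))\le D_r(\mathcal A)$. ∎

### 3.4. Reducing the defect

**Lemma 5.** *Let $\delta>0$, and let $(X,q,N)$ be a datum with $N\circ q\le\delta$ on $X$. There are continuous seminorms $(N_i)_{i\in I}$ on $G$ and a map*
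$$\Phi:\prod_{i\in I}\mathcal C(X,q,N_i)\to\mathcal C(X,q,N)$$
*such that, for all $r$ and all nonempty $\mathcal A_i\subseteq\mathcal C(X,q,N_i)$,*
$$D_r\Big(\Phi\Big(\prod_i\mathcal A_i\Big)\Big)\le80\sqrt\delta\,r^2\,\omega\Big(\sup_iD_r(\mathcal A_i)\Big).$$

*Proof.* Let $I=\{1,2,\dots\}\times X$. For each $k\ge1$, use (F6) to choose a partition of unity $(g_{k,z})_{z\in X}$ such that $g_{k,z}(x)>0$ implies $N(q(z^{-1}x))<2^{-k}\delta$. Put
$$N_{k,z}(h)=2^k\delta^{-1}\big(N(h)+N(q(z)^{-1}h\,q(z))\big).$$

Let functions $\varphi_{k,z}\in\mathcal C(X,q,N_{k,z})$ be given. Let $Y=F(X)\times X$ be the edge set of the Cayley tree, where $(a,x)$ runs from $a$ to $ax$. Define
$$\kappa_k\big((a,x),(b,y)\big)=\sum_z\sqrt{g_{k,z}(x)g_{k,z}(y)}\ \varphi_{k,z}(a^{-1}b),\qquad\kappa=\sum_{k\ge1}2^{-k}\kappa_k .$$
These kernels are positive definite, take values in $[0,1]$, equal $1$ on the diagonal, and are invariant under the left action of $F(X)$. Let $Q$ be the invariant quadratic form associated with $\kappa$ by Lemma 3.

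Let $c(w):Y\to\mathbb Z$ be the signed indicator function of the path from $1$ to $w$. Then $Q(c(v^{-1}w))=Q(c(w)-c(v))$. By (F3), the function
$$\varphi(w)=\exp\big(-40\sqrt\delta\,Q(c(w))\big)$$
is positive definite. We define $\Phi((\varphi_{k,z}))=\varphi$.

*Membership in $\mathcal C(X,q,N)$.* Put
$$f(a,x)=\delta^{-1}\big(N(q(ax))-N(q(a))\big)\in[-1,1].$$
Summing along the path from $1$ to $w$ gives
$$\sum_{e\in Y}c(w)(e)f(e)=\delta^{-1}N(q(w)).$$

Let $e=(a,x)$, $e'=(b,y)$ and $\gamma=|f(e)-f(e')|$. Suppose that $\kappa_k(e,e')>1/2$. The square-root weights sum to at most $1$, so some $z$ has $g_{k,z}(x)>0$, $g_{k,z}(y)>0$ and $\varphi_{k,z}(a^{-1}b)>1/2$. Then $N_{k,z}(q(a^{-1}b))<1$, and
$$\gamma\le\delta^{-1}\big(N(q(a^{-1}b))+N(q(x^{-1}a^{-1}by))\big)<3\cdot2^{-k}.$$

If $\gamma>0$, take the least $k\ge1$ with $3\cdot2^{-k}<\gamma$. By the preceding paragraph $\kappa_k(e,e')\le1/2$, so $1-\kappa(e,e')\ge2^{-k-1}$. Minimality of $k$, together with $\gamma\le2$, gives $\gamma\le6\cdot2^{-k}$. Thus in all cases
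$$|f(e)-f(e')|\le12\,(1-\kappa(e,e')).$$
Lemma 3, applied to $f/12$, yields
$$N(q(w))\le1600\,\delta\,Q(c(w))^2.$$
Hence $N(q(w))\ge1$ implies $\varphi(w)\le\exp(-1)<1/2$.

*The defect.* Put $D=\sup_iD_r(\mathcal A_i)$, and fix $l\le r$, $\varepsilon$ and $\mathbf x$. Let $e_j=(a_j,x_j)$ and $e'_j=(b_j,y_j)$ be the $j$th edges crossed by the words $\mathbf x^\varepsilon$ and $\mathbf y^\varepsilon$. Here $a_j$ and $b_j$ are corresponding prefixes, of length $j-1$ or $j$.

We have $Q(\mathbf 1_e-\mathbf 1_{e'})=2\omega(1-\kappa(e,e'))$. The triangle inequality for $\sqrt Q$ therefore gives
$$1-\varphi\big((\mathbf x^\varepsilon)^{-1}\mathbf y^\varepsilon\big)\le80\sqrt\delta\,r^2\max_j\omega\big(1-\kappa(e_j,e_j')\big).\tag{5}$$
All terms in the sum defining $\kappa$ are nonnegative. Passing to finite partial sums, we obtain
$$\liminf_{\mathbf y\to\mathbf x}\ \inf_{(\varphi_i)\in\prod\mathcal A_i}\kappa(e_j,e'_j)\ \ge\ \sum_{k,z}2^{-k}g_{k,z}(x_j)(1-D)=1-D .$$
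Since $\omega$ is continuous and increasing, (5) gives the stated bound. ∎

### 3.5. Iteration

Put
$$\Omega_{\delta,r}(t)=\min\{1,\ 80\sqrt\delta\,r^2\omega(t)\}.$$
Apply Lemma 4 and then Lemma 5 to a datum $\Delta$ and a number $\delta>0$. This gives a family of data $\Delta_i$, which we call the *children* of $\Delta$, and a map
$$\Lambda\Phi:\prod_i\mathcal C(\Delta_i)\to\mathcal C(\Delta).$$
If each input ranges over a family with $D_r\le t$, then the outputs form a family with $D_r\le\Omega_{\delta,r}(t)$.

Each $\Omega_{\delta,r}$ is continuous and vanishes at $0$, and $\Omega_{\delta,r}(1)\to0$ as $\delta\to0$. We can therefore choose $\delta_1,\delta_2,\ldots>0$ successively so that
$$\Omega_{\delta_1,n}\circ\cdots\circ\Omega_{\delta_n,n}(1)\le1/n\qquad\text{for all }n.\tag{6}$$

Now let $X$ be a nonempty Tychonoff space, let $G=F(X)$ carry its free group topology, and let $q$ be the inclusion. Given an identity neighbourhood $V$, use (F5) to choose $N$ with $\{N<1\}\subseteq V$. Build a rooted tree of data with root $\Delta=(X,q,N)$, using $\delta_n$ to construct the children of the nodes at depth $n-1$.

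Choose an arbitrary element of $\mathcal C(\Delta')$ at each node $\Delta'$ of depth $n$, and apply the maps $\Lambda\Phi$ up to the root. Let $\mathcal B_n\subseteq\mathcal C(\Delta)$ be the set of all functions obtained in this way. The sets $\mathcal B_n$ are nonempty and decreasing, and (6) gives $D_n(\mathcal B_n)\le1/n$.

By compactness there is $\varphi\in\bigcap_n\overline{\mathcal B_n}$. It lies in $\mathcal C(\Delta)$ and satisfies $D_r(\{\varphi\})=0$ for every $r$.

Let $(\pi,\mathcal H,\xi)$ be the GNS representation of $\varphi$. For $g\in F(X)$ and $x\in X$,
$$\|\pi(y)\pi(g)\xi-\pi(x)\pi(g)\xi\|^2=2-2\varphi\big((xg)^{-1}yg\big)\to0\qquad\text{as }y\to x\text{ in }X .$$
Since $\xi$ is cyclic, $\pi|_X:X\to U(\mathcal H)$ is continuous. By the universal property of the free topological group, $\pi$ is continuous on $F(X)$. Moreover,
$$\{w:\langle\pi(w)\xi,\xi\rangle>1/2\}\subseteq\{N<1\}\subseteq V.$$
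The direct sum of these representations over all $V$ is therefore a topological embedding of $F(X)$.

Finally, let $\Gamma$ be a Hausdorff topological group. It is a Tychonoff space. The canonical continuous homomorphism $F(\Gamma)\to\Gamma$ has the inclusion $\Gamma\to F(\Gamma)$ as a continuous right inverse, so it is a quotient map. This proves Theorem C. ∎

## References

[AT] A. Arhangel'skii and M. Tkachenko, *Topological Groups and Related Structures*, Atlantis Press, 2008.

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008, Appendix C.

[C] M. Charikar, Similarity estimation techniques from rounding algorithms, *Proc. STOC 2002*, 380–388.

[D] L. Ding, On surjectively universal Polish groups, arXiv:1109.2283.

[DG] L. Ding and S. Gao, New metrics on free groups, *Topology Appl.* 154 (2007), 410–420.

[DLP] L. Ding, R. Li and B. Peng, Complete orbit equivalence relation and non-universal Polish groups, arXiv:2601.13030.

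[Gal] J. Galindo, On unitary representability of topological groups, *Math. Z.* 263 (2009), 211–220.

[G] S. Gao, *Invariant Descriptive Set Theory*, CRC Press, 2009.

[GP] S. Gao and V. Pestov, On a universality property of some abelian Polish groups, *Fund. Math.* 179 (2003), 1–15.

[HV] M. Hevessy and B. Vejnar, Classification complexity of homeomorphism group actions, arXiv:2608.30346.

[PS] G. Paolini and S. Shelah, Group metrics for graph products of cyclic groups, arXiv preprint, May 2017.

[P] V. Pestov, Forty-plus annotated questions about large topological groups, arXiv:math/0512564. Questions are numbered as cited in [U].

[S] J.-P. Serre, *Trees*, Springer, 1980, §I.5.

[U] V. V. Uspenskij, Unitary representability of free abelian topological groups, arXiv:math/0604253.
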